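\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ar}[1]{\stackrel{\rm #1}{\to}}

\begin{document}

\title{A dichotomy for graph homomorphism games}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine, for every finite graph $H$, the complexity of deciding whether the homomorphism game from a given graph to $H$ has a perfect quantum strategy. If $H$ is bipartite, the problem is solvable in polynomial time. Otherwise it is RE-complete for quantum correlations, $\Pi_2$-complete for approximately quantum correlations and coRE-complete for quantum commuting correlations. This is a quantum version of the Hell--Ne\v{s}et\v{r}il Theorem. It shows that the correlation classes are separated by homomorphism games into any prescribed non-bipartite graph. We prove that the quantum values of these games cannot be approximated, and extend the dichotomy to entanglement-assisted and to non-commutative graph homomorphisms. We show that the quantum and the quantum commuting orthogonal rank differ, answering a question of Todorov and Turowska. The proofs rest on a rigidity property of operator-valued vector colourings of minimal rank.
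\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}\label{s_intro}

The graph homomorphism game \cite{mr} is one of the basic examples of a non-local game. Each of two players receives a vertex of a graph $G$ and replies with a vertex of a graph $H$. They win if equal questions receive equal answers and adjacent questions receive adjacent answers. Their strategies are drawn from one of the correlation classes
$$\cl C_{\rm loc}\subseteq \cl C_{\rm q}\subseteq \cl C_{\rm qa}\subseteq \cl C_{\rm qc}$$
of local, quantum, approximately quantum and quantum commuting correlations. We write $G\ar{t}H$ if the game has a perfect strategy in $\cl C_{\rm t}$, and let $\Hom_{\rm t}(H)$ be the set of all such graphs $G$. Every target $H$ thus gives rise to a chain
\begin{equation}\label{eq_chain}
\Hom_{\rm loc}(H)\subseteq \Hom_{\rm q}(H)\subseteq \Hom_{\rm qa}(H)\subseteq \Hom_{\rm qc}(H).
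\end{equation}

The first term of (\ref{eq_chain}) consists of the graphs with an ordinary homomorphism to $H$. By the theorem of Hell and Ne\v{s}et\v{r}il \cite{hn}, it is recognisable in polynomial time if $H$ is bipartite, and is NP-complete otherwise. The other terms are well understood for the triangle $K_3$. Following Ji \cite{ji}, Harris \cite{harris} encoded every synchronous game in a $3$-colouring game, so the undecidability theorems of \cite{slofstra, jnvwy, mny} apply to $K_3$. Hardness of approximation was proved by Culf and Mastel \cite{cm}.

The passage from $K_3$ to other targets is obstructed by non-commutativity. A classical reduction is verified by looking at the values of several vertices at once, while a quantum strategy need not measure these vertices jointly. The usual remedy is a commutativity gadget \cite{ji}, but no such gadget exists for the complete graph $K_n$ with $n\geq 4$ \cite{cdz}. Undecidability has recently been established for odd cycles by Ciardo, Joubert and Mottet \cite{cjm}, for targets coming from association schemes by Ciardo, Hebbeker, Joubert, Krei\ss{} and Mottet \cite{chjkm}, and for all $K_n$, $n\geq 3$, by Kidmose-Frederiksen and Nielsen \cite{kn}, who also refer to forthcoming work of Culf. To our knowledge, the case of a general target has remained open.

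In this paper, we settle it. Our main result, Theorem \ref{th_main}, states that the chain (\ref{eq_chain}) collapses if $H$ is bipartite and that, for every other graph $H$,
\begin{center}
\begin{tabular}{ll}
$\Hom_{\rm q}(H)$ & is RE-complete,\\
$\Hom_{\rm qa}(H)$ & is $\Pi_2$-complete,\\
$\Hom_{\rm qc}(H)$ & is coRE-complete.
\end{tabular}
\end{center}
In particular, all inclusions in (\ref{eq_chain}) are then proper. The negative answer to Tsirelson's problem is therefore witnessed by a homomorphism game into any non-bipartite graph.

In Section \ref{s_col}, we associate with $H$ a subgraph, determined by the semidefinite program for the vector chromatic number. We consider vector colourings of this subgraph with coefficients in a tracial von Neumann algebra, and select one of minimal rank.

Section \ref{s_pow} contains the core of the argument. Composing a quantum homomorphism from a categorical power with the selected colouring, we obtain an operator-valued function that is a sum of functions of single coordinates. The presence of an odd cycle forces the summands to have orthogonal ranges, and the minimality of the rank then turns them into a projection valued measure. This measure lives in a larger algebra than the homomorphism, whose own projections need not commute. No commutativity gadget is required.

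The linearity of optimal colourings of graph products is a known phenomenon. It was exploited by Alon, Dinur, Friedgut and Sudakov \cite{adfs}, and established for vector colourings by Godsil, Roberson, Rooney, \v{S}\'{a}mal and Varvitsiotis \cite{grrsv}. Rigidity of a semidefinite bound is also the tool of \cite{chjkm}, the work closest to ours. What we add is the operator orthogonality relation of Lemma \ref{l_rigid} and the rank argument of Theorem \ref{th_decode}, neither of which needs any symmetry of $H$.

In Section \ref{s_red}, we reduce $3$-colouring to the homomorphism problem for $H$. We use the standard long code construction (see \cite{bbko}, and \cite{cjm} for its quantum version). We deduce the dichotomy and show that the reduction preserves gaps in the value of the game. With scalar coefficients, the same argument gives a short proof of the theorem of Hell and Ne\v{s}et\v{r}il.

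Finally, in Section \ref{s_app}, we turn to the notions introduced by Todorov and Turowska \cite{tt}. We extend the dichotomy to their non-commutative homomorphisms between classical graphs, and to entanglement-assisted homomorphisms. We show that their quantum orthogonal ranks $\xi_{\rm q}$ and $\xi_{\rm qc}$ are uncomputable and distinct; the latter point was left open in \cite[Subsection 10.1]{tt}. We close with an NP-complete constraint satisfaction problem whose quantum versions are in P. Thus our theorem is not an instance of a general passage from NP-hardness to undecidability.


\section{Preliminaries}\label{s_prel}

Graphs are finite and simple, and have at least one vertex. We write $a\in K$ if $a$ is a vertex of the graph $K$, and $a\sim b$ if $a$ and $b$ are adjacent; the ordered pair $(a,b)$ is then called an \emph{arc}. For a finite non-empty set $L$, the \emph{power} $K^L$ has as vertices the families $x=(x_i)_{i\in L}$ of vertices of $K$, with $x\sim y$ if $x_i\sim y_i$ for all $i$. A map $\pi:L\to L'$ induces the homomorphism $x\mapsto x\circ\pi$ from $K^{L'}$ to $K^L$.

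A \emph{tracial algebra} is a von Neumann algebra $\cl M$ equipped with a faithful normal tracial state, always denoted by $\tau$. We set $\|z\|_2=\tau(z^*z)^{1/2}$. If $y,z\in\cl M$ are positive then $\tau(yz)\geq 0$, with equality only if $yz=0$. For $Z\in M_{m,n}(\cl M)$, let $R(Z)\in M_m(\cl M)$ be its range projection and
$$\rk Z=(\Tr\otimes\tau)(R(Z)),$$
where $\Tr$ is the non-normalised trace. We have $\rk (Z^*Z)=\rk Z$. A \emph{PVM} is a finite family of projections with sum $1$.

We use four classes of tracial algebras. The class $\mathfrak A_{\rm loc}$ consists of $\bb C$ alone, and $\mathfrak A_{\rm q}$ of the finite dimensional algebras. The class $\mathfrak A_{\rm qa}$ consists of the algebras whose separable subalgebras embed into an ultrapower of the hyperfinite ${\rm II}_1$ factor, and $\mathfrak A_{\rm qc}$ of all tracial algebras. Embeddings are trace preserving. For ${\rm t}\in\{{\rm loc},{\rm qa},{\rm qc}\}$, the following facts are standard.
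\begin{itemize}
\item[(A1)] $\mathfrak A_{\rm t}$ is closed under tensor products, tracial ultraproducts, and non-zero corners with the normalised trace.
\item[(A2)] Finitely many separable members of $\mathfrak A_{\rm t}$ embed into a common factor that belongs to $\mathfrak A_{\rm t}$.
\end{itemize}
We also use that a PVM in a tracial ultraproduct lifts to a sequence of PVM's.

\begin{definition}\label{d_hom}
Let $G$ and $H$ be graphs and $\cl M$ be a tracial algebra. A \emph{weak homomorphism} from $G$ to $H$ over $\cl M$ is a family $F=(F_{x,a})_{x\in G,a\in H}$ of positive elements of $\cl M$ such that
\begin{itemize}
\item[(i)] $\rho:=\sum_{a\in H}F_{x,a}$ is invertible and does not depend on $x$;
\item[(ii)] $F_{x,a}F_{y,b}=0$ whenever $x\sim y$ and $a\not\sim b$.
\end{itemize}
We call $F$ a \emph{homomorphism} if $(F_{x,a})_{a\in H}$ is a PVM for every $x$. A homomorphism is \emph{oracular} if $F_{x,a}$ and $F_{y,b}$ commute whenever $x\sim y$.
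\end{definition}

By the description of synchronous correlations through traces \cite{psstw, kps}, we have $G\ar{t}H$ precisely when there is a homomorphism from $G$ to $H$ over a member of $\mathfrak A_{\rm t}$. We will construct oracular homomorphisms, and assume only weak ones in the converse direction. Our results therefore apply to every notion lying between the two.

If $F$ is a weak homomorphism and $c_{a,b}$ are scalars of modulus at most one then, since $\tau(F_{x,a}F_{x,b})\geq 0$,
\begin{equation}\label{eq_bound}
\Big|\sum_{a,b\in H}c_{a,b}\,\tau(F_{x,a}F_{x,b})\Big|\leq\tau(\rho^2).
\end{equation}

The next observation goes back to \cite{ji}.

\begin{lemma}\label{l_ji}
If $(p_i)_{i=1}^3$ and $(q_i)_{i=1}^3$ are PVM's with $p_iq_i=0$ for all $i$, then $p_i$ commutes with $q_j$ for all $i,j$.
\end{lemma}

\begin{proof}
Let $i,j,k$ be distinct. Then $p_iq_jp_k=p_i(1-q_i-q_k)p_k=0$ and $p_iq_jp_j=0$. Hence $p_iq_j=p_iq_jp_i$ is self-adjoint.
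\end{proof}

Let $w$ be a probability distribution of full support on the edges of $G$. The \emph{defect} $\delta_{\rm t}(G,w;H)$ is the infimum of
\begin{equation}\label{eq_def}
\sum_{\{x,y\}}w(\{x,y\})\sum_{a\not\sim b}\tau(F_{x,a}F_{y,b})
\end{equation}
over all PVM's $(F_{x,a})_{a\in H}$, $x\in G$, in a member of $\mathfrak A_{\rm t}$. Thus $1-\delta_{\rm t}(G,w;H)$ is the synchronous value of the game. Passing to ultraproducts and lifting PVM's, one sees that $\delta_{\rm q}=\delta_{\rm qa}$, and that $\delta_{\rm qa}(G,w;H)=0$ precisely when $G\ar{qa}H$.

We collect the known hardness results that we need. Hardness refers to computable many-one reductions.

\begin{theorem}\label{th_known}
The following hold.
\begin{itemize}
\item[(i)] From a Turing machine one can compute a graph $G$ such that $G\ar{q}K_3$ if the machine halts, and $G\notin\Hom_{\rm qa}(K_3)$ otherwise.
\item[(ii)] $\Hom_{\rm qa}(K_3)$ is $\Pi_2$-hard and $\Hom_{\rm qc}(K_3)$ is {\rm coRE}-hard.
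\item[(iii)] There exists $\epsilon_0>0$ with the following property. From a Turing machine one can compute a graph $G$ and a rational distribution $w$ such that $\delta_{\rm q}(G,w;K_3)=0$ if the machine halts, and $\delta_{\rm q}(G,w;K_3)\geq\epsilon_0$ otherwise.
\end{itemize}
\end{theorem}

Indeed, Harris \cite{harris} constructs from any synchronous game a graph $G$ such that, for each ${\rm t}$, the game has a perfect strategy in $\cl C_{\rm t}$ if and only if $G\ar{t}K_3$. Part (i) follows by applying this to \cite{jnvwy}, and part (ii) by applying it to \cite{mny} and to \cite{slofstra, kps}. Part (iii) is the $3$-colouring theorem of \cite{cm}, with the succinctly presented games written out in full.


\section{Stresses and operator colourings}\label{s_col}

In this section and the next, $H$ is a fixed non-bipartite graph with vertex set $A$.

\subsection{The stressed subgraph}\label{ss_stress}

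A \emph{weight} on $H$ is a symmetric probability distribution $\mu$ on $A\times A$, supported by the arcs of $H$. Its \emph{marginal} is given by $\nu(a)=\sum_b\mu(a,b)$. For $\ell\geq 0$, we call $\mu$ \emph{$\ell$-bounded} if
$$\sum_{a,b\in A}\mu(a,b)g(a)g(b)\geq-\ell\sum_{a\in A}\nu(a)g(a)^2,\ \ \ g:A\to\bb R.$$
The next proposition is the known duality for the vector chromatic number of $H$, which equals $1+1/\lambda$ \cite{kms, bilu}. We include the proof.

\begin{proposition}\label{p_sdp}
There exist $\lambda\in(0,1)$ and unit vectors $\xi_a\in\bb R^A$, $a\in A$, such that
\begin{itemize}
\item[(i)] $H$ has a $\lambda$-bounded weight;
\item[(ii)] $\langle\xi_a,\xi_b\rangle=-\lambda$ whenever $\mu(a,b)>0$ for some $\lambda$-bounded weight $\mu$.
\end{itemize}
\end{proposition}

\begin{proof}
Consider the problem of maximising $\ell$ over the real positive semidefinite matrices $C$ with unit diagonal and with $C_{a,b}\leq-\ell$ for $a\sim b$. Its dual is to minimise $\sum_a d_a$ over the vectors $d\in\bb R^A$ and the weights $\mu$ for which $\diag(d)+\mu$ is positive semidefinite. Both programs are strictly feasible, so they attain a common optimal value $\lambda$. Let $C$ be optimal, and write $C_{a,b}=\langle\xi_a,\xi_b\rangle$. For an optimal pair $(d,\mu)$, we have
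$$0\leq\Tr\big((\diag(d)+\mu)C\big)=\lambda+\sum_{a,b}\mu(a,b)C_{a,b}\leq 0.$$
Hence $C_{a,b}=-\lambda$ on the support of $\mu$, and $(\diag(d)+\mu)C=0$. The diagonal entries of the last identity give $d=\lambda\nu$, which proves (i). If $\mu$ is any $\lambda$-bounded weight then $(\lambda\nu,\mu)$ is an optimal pair, which proves (ii).

A regular simplex shows that $\lambda\geq 1/(|A|-1)$. Clearly $\lambda\leq 1$. Equality would give $\xi_a=-\xi_b$ for all $a\sim b$, and this is impossible on an odd cycle.
\end{proof}

We keep this $\lambda$ from now on, and call a $\lambda$-bounded weight a \emph{stress}. The stresses form a convex set, so there is a stress whose support contains the supports of all others. Let $H_0$ be the subgraph of $H$ formed by the edges in this support and their endpoints. We refer to the connected components of $H_0$ as the \emph{stressed components} of $H$. For example, if $H=K_n$ then $\lambda=1/(n-1)$, the uniform weight is a stress, and $H_0=K_n$.

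Let $K$ be a stressed component. Restricting the maximal stress to $K$ and normalising, we obtain a stress $\mu$ whose support is the set of all arcs of $K$. Let $\nu$ be its marginal, and set
$$(Tf)(a)=\sum_{b\in K}\frac{\mu(a,b)}{\nu(a)}f(b),\ \ \ a\in K.$$
The operator $T$ is self-adjoint on $L^2(K,\nu)$ and has spectrum in $[-\lambda,1]$. Since $K$ is connected, only the constant functions are fixed by $T$. We apply $T$ and its tensor powers to vector-valued functions as well. On $K^L$, the symbol $\bb E$ denotes the average over a vertex with law $\nu^{\otimes L}$, or over an arc with law $\mu^{\otimes L}$. Every vertex and every arc of $K^L$ has positive probability.

\begin{lemma}\label{l_spec}
The operator $T^{\otimes L}+\lambda$ is positive. Its kernel consists of the functions $x\mapsto\sum_{i\in L}f_i(x_i)$, where $Tf_i=-\lambda f_i$ for all $i$.
\end{lemma}

\begin{proof}
The operator $T^{\otimes L}$ is diagonal in a basis of products of eigenfunctions of $T$. A negative product of eigenvalues has a factor in $[-\lambda,0)$, and its other factors lie in $(-1,1]$. It is therefore at least $-\lambda$. Equality holds only if one factor equals $-\lambda$ and all the others equal $1$.
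\end{proof}

\subsection{Colourings of minimal rank}\label{ss_min}

\begin{definition}\label{d_col}
Let $K$ be a subgraph of $H_0$ and $\cl N$ be a tracial algebra. An \emph{operator colouring} of $K$ over $\cl N$ is a family $v=(v_a)_{a\in K}$ in $M_{m,1}(\cl N)$, for some $m$, such that
$$v_a^*v_a=1\ \mbox{ for all } a,\ \ \mbox{ and }\ \ v_a^*v_b=-\lambda 1\ \mbox{ whenever } a\sim b.$$
Its \emph{rank} $\rk v$ is the rank of the Gram matrix $(v_a^*v_b)_{a,b\in K}$.
\end{definition}

Equivalently, $\rk v$ is the value of $\Tr\otimes\tau$ on the projection $\vee_{a}R(v_a)$; in particular, $\rk v\geq 1$. By Proposition \ref{p_sdp} (ii), $H_0$ has an operator colouring over $\bb C$. Let $r_{\rm t}(K)$ be the infimum of the ranks of the operator colourings of $K$ over members of $\mathfrak A_{\rm t}$.

\begin{proposition}\label{p_min}
Let ${\rm t}\in\{{\rm loc},{\rm qa},{\rm qc}\}$. There exist a stressed component $K$, an algebra $\cl N\in\mathfrak A_{\rm t}$ and an operator colouring $v$ of the whole graph $H_0$ over $\cl N$, such that $\rk v=r_{\rm t}(K)$.
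\end{proposition}

\begin{proof}
Let $K$ be any stressed component. The Gram matrices of its operator colourings are precisely the positive matrices with entries $1$ on the diagonal and $-\lambda 1$ on the arcs; a colouring is recovered from the columns of the square root. Choose such matrices $\Gamma_n$ over algebras $\cl N_n\in\mathfrak A_{\rm t}$, with $\rk\Gamma_n\to r_{\rm t}(K)$. They are uniformly bounded, and so define a matrix $\Gamma$ of the same kind over the ultraproduct. The projection represented by $(R(\Gamma_n))_n$ dominates $R(\Gamma)$ and has trace $r_{\rm t}(K)$. By (A1), the infimum $r_{\rm t}(K)$ is attained.

Choose a minimiser for each stressed component. By (A2), we may assume that all of them have entries in a single factor $\cl N\in\mathfrak A_{\rm t}$, and that their columns have the same length $m$. Let $K$ be a component for which $r_{\rm t}(K)$ is largest, and let $q$ be the join of the range projections of its minimiser. Since $M_m(\cl N)$ is a factor, the corresponding projection of any other component is equivalent to a subprojection of $q$. Multiplying each minimiser on the left by a partial isometry that implements this equivalence, we obtain an operator colouring $v$ of $H_0$ with $\vee_a R(v_a)=q$.
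\end{proof}


\section{Homomorphisms from powers}\label{s_pow}

\subsection{Rigidity}\label{ss_rig}

Let $K$ be a stressed component and $\cl M$ be a tracial algebra. For a function $V:K^L\to M_{m,1}(\cl M)$, set
\begin{equation}\label{eq_W}
V_i(a)=\bb E\left[V(x)\,|\,x_i=a\right]\ \ \mbox{ and }\ \ W_i=\sum_{a\in K}\nu(a)V_i(a)^*V_i(a),\ \ \ i\in L.
\end{equation}

\begin{lemma}\label{l_rigid}
Suppose that $V(x)^*V(y)=-\lambda 1$ whenever $x\sim y$, and that $\phi(V(x)^*V(x))\leq 1$ for all $x$, where $\phi$ is a faithful state of $\cl M$. Then
\begin{itemize}
\item[(i)] $V(x)=\sum_{i\in L}V_i(x_i)$, and $TV_i=-\lambda V_i$ for all $i$;
\item[(ii)] $V_i(a)^*V_j(b)=0$ for all $i\neq j$ and all $a,b\in K$;
\item[(iii)] $\sum_{i\in L}W_i=1$, $V_i(a)^*V_i(a)=W_i$ for all $a$, and $V_i(a)^*V_i(b)=-\lambda W_i$ whenever $a\sim b$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Equip $M_{m,1}(\cl M)$ with the inner product $\langle Y,Z\rangle=\phi(Z^*Y)$. Then
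$$\left\langle (T^{\otimes L}+\lambda)V,V\right\rangle=-\lambda+\lambda\,\bb E\,\phi(V(x)^*V(x))\leq 0.$$
By Lemma \ref{l_spec}, $T^{\otimes L}V=-\lambda V$, and $V$ is a sum of eigenfunctions of single coordinates. These have mean zero, and hence coincide with the functions $V_i$.

(ii) Since $(T^{\otimes L}V)(x)$ is an average of the values of $V$ at neighbours of $x$,
\begin{equation}\label{eq_unit}
V(x)^*V(x)=-\lambda^{-1}V(x)^*(T^{\otimes L}V)(x)=1,\ \ \ x\in K^L.
\end{equation}
Fix $i\neq j$ and set $B(a,b)=V_i(a)^*V_j(b)$. We use the following observation: a function of two independent variables that has mean zero in each of them, and has the form $f(s)+f'(s')$, vanishes identically.

Expand (\ref{eq_unit}) by means of (i), and average over all coordinates other than $i$ and $j$. The only remaining terms that involve both $x_i$ and $x_j$ are $B(x_i,x_j)$ and its adjoint, and these have mean zero in each variable. By the observation,
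\begin{equation}\label{eq_B1}
B(a,b)+B(a,b)^*=0,\ \ \ a,b\in K.
\end{equation}
Now treat the identity $V(x)^*V(y)=-\lambda 1$ in the same way, taking as independent variables the arcs $(x_k,y_k)$, $k\in L$. We obtain
\begin{equation}\label{eq_B2}
B(x_i,y_j)+B(y_i,x_j)^*=0\ \ \mbox{ whenever } x_i\sim y_i \mbox{ and } x_j\sim y_j.
\end{equation}
By (\ref{eq_B1}) and (\ref{eq_B2}), $B(a,b)=B(a',b')$ whenever $a\sim a'$ and $b\sim b'$. Averaging over $a'$ and $b'$ gives
$$B=(T\otimes T)B=\lambda^2B.$$
Since $\lambda<1$, we conclude that $B=0$.

(iii) By (ii) and (\ref{eq_unit}), $\sum_iV_i(x_i)^*V_i(x_i)=1$ for all $x$. Varying one coordinate at a time, we see that the $i$-th summand is constant, and hence equal to $W_i$. Similarly, $\sum_iV_i(x_i)^*V_i(y_i)=-\lambda 1$ for all $x\sim y$, so $V_i(a)^*V_i(b)$ takes the same value on all arcs $(a,b)$. Averaging over $b$ shows that this value is $V_i(a)^*(TV_i)(a)=-\lambda W_i$.
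\end{proof}

\begin{remark}\label{r_cliff}
{\rm Part (ii) fails for a single edge, where $\lambda=1$. Indeed, label its endpoints by $\pm 1$, let $c_i$, $i\in L$, be anticommuting self-adjoint unitaries, and set $V(x)=|L|^{-1/2}\sum_ix_ic_i$. The hypotheses of the lemma hold, but the summands are invertible.}
\end{remark}

The next lemma shows that only the stressed edges of $H$ are used by homomorphisms from $K^L$.

\begin{lemma}\label{l_supp}
Let $F$ be a weak homomorphism from $K^L$ to $H$ over $\cl M$. If $x\sim y$ and $(a,b)$ is not an arc of $H_0$, then $F_{x,a}F_{y,b}=0$. In particular, $F_{x,a}=0$ if $a\notin H_0$.
\end{lemma}

\begin{proof}
After scaling, we may assume that $\tau(\rho^2)=1$. Set $\mu'(a,b)=\bb E\,\tau(F_{x,a}F_{y,b})$, the average being taken over the arcs $(x,y)$. Then $\mu'$ is a weight on $H$, with marginal $\nu'(a)=\bb E\,\tau(F_{x,a}\rho)$. Given $g:A\to\bb R$, let $Z(x)=\sum_ag(a)F_{x,a}$. Since $\tau(F_{x,a}F_{x,b})\geq 0$ and $2g(a)g(b)\leq g(a)^2+g(b)^2$,
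$$\tau(Z(x)^2)\leq\sum_{a\in A}g(a)^2\tau(F_{x,a}\rho).$$
Lemma \ref{l_spec} now gives
$$\sum_{a,b}\mu'(a,b)g(a)g(b)=\bb E\,\tau(Z(x)Z(y))\geq-\lambda\,\bb E\,\tau(Z(x)^2)\geq-\lambda\sum_a\nu'(a)g(a)^2.$$
Thus $\mu'$ is a stress, and is supported by the arcs of $H_0$. The first claim follows because all terms in the average defining $\mu'(a,b)$ are non-negative. If $a\notin H_0$ and $y$ is a neighbour of $x$, then $F_{x,a}\rho=\sum_bF_{x,a}F_{y,b}=0$.
\end{proof}

\subsection{Decoding}\label{ss_dec}

Fix ${\rm t}\in\{{\rm loc},{\rm qa},{\rm qc}\}$, and let $K$, $\cl N$ and $v\subseteq M_{m,1}(\cl N)$ be as in Proposition \ref{p_min}. Given a weak homomorphism $F$ from $K^L$ to $H$ over $\cl M$, set
\begin{equation}\label{eq_VF}
V^F(x)=\sum_{a\in H_0}F_{x,a}\rho^{-1}\otimes v_a\ \in M_{m,1}(\cl M\bar\otimes\cl N),
\end{equation}
and let $V_i^F$ and $W_i^F$ be defined by (\ref{eq_W}). For $\pi:L\to L'$, the formula $F^\pi_{x,a}=F_{x\circ\pi,a}$ defines a weak homomorphism $F^\pi$ from $K^{L'}$ to $H$.

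\begin{theorem}\label{th_decode}
Let $\cl M\in\mathfrak A_{\rm t}$ and $F$ be a weak homomorphism from $K^L$ to $H$ over $\cl M$. Then $(W^F_i)_{i\in L}$ is a PVM in $\cl M\bar\otimes\cl N$. Moreover, for every $\pi:L\to L'$,
\begin{equation}\label{eq_minor}
W_j^{F^\pi}=\sum_{i\in\pi^{-1}(j)}W_i^F,\ \ \ j\in L'.
\end{equation}
\end{theorem}

\begin{proof}
We omit the superscript $F$, and write $\cl P=\cl M\bar\otimes\cl N$ and $r=r_{\rm t}(K)$. If $x\sim y$ then, by Lemma \ref{l_supp},
$$V(x)^*V(y)=\sum_{a,b\in H_0}\rho^{-1}F_{x,a}F_{y,b}\rho^{-1}\otimes v_a^*v_b=-\lambda\,\rho^{-1}\rho^2\rho^{-1}\otimes 1=-\lambda 1.$$
Let $\phi$ be the faithful state of $\cl P$ given by $\phi(z)=\tau((\rho\otimes 1)z(\rho\otimes 1))/\tau(\rho^2)$. By (\ref{eq_bound}),
$$\phi(V(x)^*V(x))=\frac{1}{\tau(\rho^2)}\sum_{a,b\in H_0}\tau(F_{x,a}F_{x,b})\,\tau(v_a^*v_b)\leq 1.$$
Thus Lemma \ref{l_rigid} applies to $V$.

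Let $q=\vee_aR(v_a)$ and $Q_i=\vee_{a\in K}R(V_i(a))$, $i\in L$. By (\ref{eq_VF}), the range of every $V(x)$ lies under $1\otimes q$, and hence $Q_i\leq 1\otimes q$. By Lemma \ref{l_rigid} (ii), the projections $Q_i$ are mutually orthogonal. Since $\rk v=r$,
\begin{equation}\label{eq_up}
\sum_{i\in L}(\Tr\otimes\tau)(Q_i)\leq r.
\end{equation}

Let $s_i\in\cl P$ be the support projection of $W_i$. By Lemma \ref{l_rigid} (iii), the polar decomposition of $V_i(a)$ has the form $u_i(a)W_i^{1/2}$, where $u_i(a)^*u_i(a)=s_i$ and $R(u_i(a))=R(V_i(a))$. If $a\sim b$ then
$$W_i^{1/2}u_i(a)^*u_i(b)W_i^{1/2}=-\lambda W_i,$$
and hence $u_i(a)^*u_i(b)=-\lambda s_i$. Suppose that $s_i\neq 0$. Then $(u_i(a)^*u_i(b))_{a,b\in K}$ is the Gram matrix of an operator colouring of $K$ over the corner $s_i\cl Ps_i$, which belongs to $\mathfrak A_{\rm t}$ by (A1). Its rank with respect to the normalised trace of the corner is at least $r$. In terms of the trace of $\cl P$, this says that
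\begin{equation}\label{eq_down}
(\Tr\otimes\tau)(Q_i)\geq r\,\tau(s_i).
\end{equation}
The last inequality is trivial if $s_i=0$.

By (\ref{eq_up}) and (\ref{eq_down}), $\sum_i\tau(s_i)\leq 1$. On the other hand, $\sum_iW_i=1$, so that $W_i\leq s_i$ and $\sum_i\tau(W_i)=1$. Since $\tau$ is faithful, $W_i=s_i$ for every $i$. Thus $(W_i)_{i\in L}$ is a PVM.

Finally, $V^{F^\pi}(x)=\sum_{i\in L}V_i(x_{\pi(i)})$, and therefore $V_j^{F^\pi}=\sum_{i\in\pi^{-1}(j)}V_i$. Identity (\ref{eq_minor}) follows from Lemma \ref{l_rigid} (ii).
\end{proof}


\section{Reduction and dichotomy}\label{s_red}

\subsection{The reduction}\label{ss_red}

Let $I=\{1,2,3\}$ and $D=\{(i,j)\in I\times I:i\neq j\}$, and let $\pi_1,\pi_2:D\to I$ be the coordinate maps. Given graphs $G$ and $K$, orient the edges of $G$ arbitrarily. Take a copy of $K^I$ for each vertex of $G$, and a copy of $K^D$ for each edge. For every edge $e=(u,u')$ and every $x\in K^I$, identify
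\begin{itemize}
\item the vertex $x$ of the copy at $u$ with the vertex $x\circ\pi_1$ of the copy at $e$;
\item the vertex $x$ of the copy at $u'$ with the vertex $x\circ\pi_2$ of the copy at $e$.
\end{itemize}
Denote the resulting graph by $G[K]$. The equality $x\circ\pi_1=y\circ\pi_2$ holds only if $x$ and $y$ are the same constant family. It follows that no two vertices of one copy are identified, so $G[K]$ has no loops.

For a non-bipartite graph $H$, let $G_H$ be the disjoint union of the graphs $G[K]$, where $K$ ranges over the stressed components of $H$. For fixed $H$, the graph $G_H$ is computable from $G$ in polynomial time.

\begin{theorem}\label{th_red}
Let $H$ be a non-bipartite graph, $G$ be a graph and ${\rm t}\in\{{\rm loc},{\rm qa},{\rm qc}\}$. The following are equivalent:
\begin{itemize}
\item[(i)] $G\ar{t}K_3$;
\item[(ii)] there is an oracular homomorphism from $G_H$ to $H$ over a member of $\mathfrak A_{\rm t}$;
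\item[(iii)] $G_H\ar{t}H$;
\item[(iv)] there is a weak homomorphism from $G_H$ to $H$ over a member of $\mathfrak A_{\rm t}$.
\end{itemize}
The implications {\rm (i)$\Rightarrow$(ii)$\Rightarrow$(iii)$\Rightarrow$(iv)} hold for ${\rm t}={\rm q}$ as well.
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii) Let $(p^u_i)_{i\in I}$, $u\in G$, be a homomorphism from $G$ to $K_3$ over $\cl M$. For an edge $e=(u,u')$, set $p^e_{(i,j)}=p^u_ip^{u'}_j$. By Lemma \ref{l_ji}, this is a PVM indexed by $D$, whose marginals are $p^u$ and $p^{u'}$. Let $K$ be a subgraph of $H$. If $x$ lies in the copy of $K^L$ at a vertex or an edge $n$ of $G$, set
$$F_{x,a}=\sum_{l\in L,\,x_l=a}p^n_l,\ \ \ a\in H.$$
This definition respects the identifications in $G[K]$. Every edge $\{x,y\}$ of $G[K]$ comes from a single copy. Hence $F_{x,a}$ and $F_{y,b}$ commute, and their product is the sum of the projections $p_l^n$ with $x_l=a$ and $y_l=b$. This sum is empty unless $a\sim b$.

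(ii)$\Rightarrow$(iii)$\Rightarrow$(iv) are trivial.

(iv)$\Rightarrow$(i) Let $K$ and $\cl N$ be as in Proposition \ref{p_min}, and let $F$ be a weak homomorphism from $G[K]$ to $H$ over $\cl M\in\mathfrak A_{\rm t}$. Applying Theorem \ref{th_decode} to the restrictions of $F$ to the copies of $K^I$ and $K^D$, we obtain PVM's $(W_i^u)_{i\in I}$ and $(W^e_l)_{l\in D}$ in $\cl M\bar\otimes\cl N$. If $e=(u,u')$ then, by (\ref{eq_minor}),
$$W_i^uW_i^{u'}=\sum_{j\neq i}\sum_{k\neq i}W^e_{(i,j)}W^e_{(k,i)}=0,\ \ \ i\in I.$$
Thus the PVM's $W^u$ form a homomorphism from $G$ to $K_3$ over $\cl M\bar\otimes\cl N\in\mathfrak A_{\rm t}$.
\end{proof}

\begin{remark}\label{r_red}
{\rm {\bf (i)} For ${\rm t}={\rm loc}$, Theorem \ref{th_red} is a polynomial time reduction from $3$-colouring, and so yields the theorem of \cite{hn}.

{\bf (ii)} Together with \cite{harris}, it shows that every synchronous game is equivalent, in each of the models ${\rm loc}$, ${\rm qa}$ and ${\rm qc}$, to a homomorphism game into $H$.

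{\bf (iii)} We do not know if (iii) implies (i) when ${\rm t}={\rm q}$, since the minimal rank need not be attained in finite dimensions. This implication is not needed below.}
\end{remark}

\subsection{Perfect strategies}\label{ss_perf}

\begin{lemma}\label{l_bip}
Let $H$ be bipartite. If there is a weak homomorphism from $G$ to $H$, then $G\ar{loc}H$.
\end{lemma}

\begin{proof}
Let $F$ be a weak homomorphism. Choose signs $\epsilon_a$, $a\in H$, that differ on adjacent vertices, and set $Z_x=\sum_a\epsilon_aF_{x,a}$. If $x\sim y$ then $Z_xZ_y=-\rho^2$. By (\ref{eq_bound}), $\|Z_x\|_2\leq\|\rho\|_2$ for every $x$, and hence $Z_y=-Z_x\neq 0$. Thus $G$ has no odd cycle. If $H$ has no edges then neither does $G$, since an edge of $G$ would give $\rho^2=0$.
\end{proof}

\begin{theorem}\label{th_main}
Let $H$ be a graph.
\begin{itemize}
\item[(i)] If $H$ is bipartite, then the four sets in (\ref{eq_chain}) coincide and are recognisable in polynomial time.
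\item[(ii)] If $H$ is not bipartite, then $\Hom_{\rm q}(H)$ is {\rm RE}-complete, $\Hom_{\rm qa}(H)$ is $\Pi_2$-complete and $\Hom_{\rm qc}(H)$ is {\rm coRE}-complete. In particular, all inclusions in (\ref{eq_chain}) are proper.
\end{itemize}
The same statements hold if only oracular homomorphisms are allowed.
\end{theorem}

\begin{proof}
Part (i) follows from Lemma \ref{l_bip}. Suppose that $H$ is not bipartite. The hardness of $\Hom_{\rm qa}(H)$ and of $\Hom_{\rm qc}(H)$ follows from Theorem \ref{th_known} (ii) and Theorem \ref{th_red}. Let $G$ be the graph assigned to a Turing machine in Theorem \ref{th_known} (i). If the machine halts then $G_H$ has an oracular homomorphism to $H$ over a finite dimensional algebra. Otherwise, Theorem \ref{th_red} with ${\rm t}={\rm qa}$ gives:
\begin{equation}\label{eq_no}
\mbox{there is no weak homomorphism from $G_H$ to $H$ over a member of $\mathfrak A_{\rm qa}$}.
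\end{equation}
Since $\mathfrak A_{\rm q}\subseteq\mathfrak A_{\rm qa}$, the set $\Hom_{\rm q}(H)$ is RE-hard. These arguments cover the oracular versions as well.

The upper bounds are standard. The existence of a homomorphism in a given finite dimension is decidable, being a sentence in the theory of real closed fields. We have $G\ar{qa}H$ if and only if, for every $k$, the defining relations can be satisfied within $1/k$ in $\|\cdot\|_2$ by matrices of some size. The absence of a homomorphism over any tracial algebra is detected at a finite level of the tracial semidefinite hierarchy (see \cite{psstw}). In the oracular case, one adds the commutation relations to the defining relations.

Finally, $\Hom_{\rm loc}(H)$ is decidable, so the four sets have pairwise different complexities.
\end{proof}

\subsection{Approximate strategies}\label{ss_app}

Let $w$ be a distribution of full support on the edges of $G$. Define the distribution $w[K]$ on the edges of $G[K]$ by choosing an edge $e$ according to $w$, and then a uniformly random edge in the copy of $K^D$ at $e$. We assume that $G$ has no isolated vertices, so that $w[K]$ has full support.

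\begin{proposition}\label{p_gap}
Let $H$ be non-bipartite, ${\rm t}\in\{{\rm qa},{\rm qc}\}$, and $K$ be as in Proposition \ref{p_min}. For every $\epsilon>0$ there exists $\delta>0$ such that, for all $G$ and $w$,
$$\delta_{\rm t}(G[K],w[K];H)<\delta\ \ \Longrightarrow\ \ \delta_{\rm t}(G,w;K_3)<\epsilon.$$
\end{proposition}

\begin{proof}
Let $F$ be any family of PVM's in an algebra $\cl M\in\mathfrak A_{\rm t}$, indexed by the vertices of $K^I$. Formulas (\ref{eq_VF}) and (\ref{eq_W}), with $\rho=1$, still define elements $W_i^F$ of $\cl M\bar\otimes\cl N$. Choose a PVM $(p_i^F)_{i\in I}$ in this algebra for which $\sum_i\|p_i^F-W_i^F\|_2$ is at most twice its infimum over all PVM's.

We claim that there exists $\eta>0$ with the following property. If $F$ is a family of PVM's indexed by $K^D$, in a member of $\mathfrak A_{\rm t}$, and the quantity (\ref{eq_def}) for the uniform distribution is less than $\eta$, then
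\begin{equation}\label{eq_loc}
\sum_{i\in I}\tau\big(p_i^{F^{\pi_1}}p_i^{F^{\pi_2}}\big)<\epsilon/2.
\end{equation}
Suppose not, and take families $F_n$ over algebras $\cl M_n$ that violate (\ref{eq_loc}), while the quantities (\ref{eq_def}) tend to zero. They define a homomorphism $F$ from $K^D$ to $H$ over the ultraproduct $\cl M$ of the algebras $\cl M_n$. Embed $\cl M\bar\otimes\cl N$ into the ultraproduct of the algebras $\cl M_n\bar\otimes\cl N$. For $k=1,2$, the element $W_i^{F^{\pi_k}}$ is represented by the sequence $(W_i^{F_n^{\pi_k}})_n$. By Theorem \ref{th_decode}, $W^{F^{\pi_k}}$ is a PVM, and so lifts to a sequence of PVM's. Hence $W_i^{F^{\pi_k}}$ is also represented by $(p_i^{F_n^{\pi_k}})_n$. But $W_i^{F^{\pi_1}}W_i^{F^{\pi_2}}=0$ by (\ref{eq_minor}), a contradiction.

Set $\delta=\eta\epsilon/2$, and let $F$ be a family of PVM's on $G[K]$ for which (\ref{eq_def}) is less than $\delta$. Assign to each vertex $u$ of $G$ the PVM $p^{F_u}$, where $F_u$ is the restriction of $F$ to the copy at $u$. By Markov's inequality, the edges of $G$ that violate (\ref{eq_loc}) have total weight less than $\epsilon/2$. The left hand side of (\ref{eq_loc}) never exceeds $1$, and so $\delta_{\rm t}(G,w;K_3)<\epsilon$.
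\end{proof}

\begin{theorem}\label{th_gap}
For every non-bipartite graph $H$ there exists $\epsilon_H>0$ such that it is {\rm RE}-hard, given a graph $G$ and a rational distribution $w$ on its edges, to distinguish the case $\delta_{\rm q}(G,w;H)=0$ from the case $\delta_{\rm q}(G,w;H)\geq\epsilon_H$.
\end{theorem}

\begin{proof}
Let $(G,w)$ be as in Theorem \ref{th_known} (iii), with isolated vertices removed, and let $K$ be as in Proposition \ref{p_min} for ${\rm t}={\rm qa}$. Recall that $\delta_{\rm q}=\delta_{\rm qa}$. If the machine halts then $G\ar{qa}K_3$, and hence $G[K]\ar{qa}H$ by Theorem \ref{th_red}. Otherwise $\delta_{\rm q}(G[K],w[K];H)\geq\epsilon_H$, where $\epsilon_H$ is the number assigned to $\epsilon_0$ by Proposition \ref{p_gap}.
\end{proof}


\section{Related homomorphism problems}\label{s_app}

\subsection{Non-commutative and entanglement-assisted homomorphisms}\label{ss_nc}

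In \cite[Subsection 10.2]{tt}, a graph $G$ is represented by the subspace $\cl U_G={\rm span}\{e_x\otimes e_y:x\sim y\}$, and homomorphisms between such subspaces are defined through tracial quantum no-signalling correlations. For ${\rm t}\in\{{\rm q},{\rm qc}\}$, the relation $\cl U_G\ar{t}\cl U_H$ amounts to the following. There is a positive matrix $(g_{x,x',a,a'})$ over a member of $\mathfrak A_{\rm t}$ such that $\sum_ag_{x,x',a,a}=\delta_{x,x'}1$ and
\begin{equation}\label{eq_nc}
\sum_{x\sim y}\sum_{a\not\sim b}\tau(g_{x,x,a,a}\,g_{y,y,b,b})=0.
\end{equation}

An \emph{entanglement-assisted homomorphism} \cite{cmrssw, stahlke}, written $G\ar{*}H$, is a weak homomorphism over a matrix algebra. It describes the zero-error transmission of a source with characteristic graph $G$ through one use of a channel whose confusability graph is the complement of $H$. The relations $\ar{*}$ and $\ar{q}$ are known to differ \cite{m}.

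\begin{corollary}\label{c_nc}
Let $H$ be a graph, and consider the problems of deciding, for a given graph $G$, whether
$$G\ar{*}H,\ \ \ \cl U_G\ar{q}\cl U_H,\ \ \mbox{ or }\ \ \cl U_G\ar{qc}\cl U_H.$$
If $H$ is bipartite, all three are solvable in polynomial time. Otherwise, the first two are {\rm RE}-hard and the third is {\rm coRE}-hard.
\end{corollary}

\begin{proof}
A homomorphism $F$ yields the solution $g_{x,x',a,a'}=\delta_{x,x'}\delta_{a,a'}F_{x,a}$ of (\ref{eq_nc}). Conversely, any solution yields the weak homomorphism $F_{x,a}=g_{x,x,a,a}$. Each of the three relations thus lies between the existence of a homomorphism and that of a weak homomorphism, over $\mathfrak A_{\rm q}$ in the first two cases and over $\mathfrak A_{\rm qc}$ in the third. The claims follow from Lemma \ref{l_bip}, Theorems \ref{th_known} and \ref{th_red}, and (\ref{eq_no}).
\end{proof}

\subsection{Quantum orthogonal ranks}\label{ss_xi}

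Let ${\rm t}\in\{{\rm q},{\rm qc}\}$. The parameter $\xi_{\rm t}(G)$ is defined in \cite[Subsection 10.1]{tt} through tracial classical-to-quantum correlations. Explicitly, it is the least $d$ for which there exist $\cl M\in\mathfrak A_{\rm t}$ and positive elements $E_x\in M_d\otimes\cl M$, $x\in G$, such that
\begin{equation}\label{eq_xi}
(\Tr\otimes{\rm id})(E_x)=1\ \mbox{ for all }x,\ \ \mbox{ and }\ \ E_xE_y=0\ \mbox{ whenever }x\sim y.
\end{equation}
A solution for $d$ gives one for every larger dimension. It is shown there that $\xi_{\rm q}(K_{d^2})=\xi_{\rm qc}(K_{d^2})=d$.

\begin{lemma}\label{l_xi}
Let $d\geq 2$, $n=d^2$ and ${\rm t}\in\{{\rm q},{\rm qc}\}$. For every graph $G$, we have $\xi_{\rm t}(G[K_n])\leq d$ if and only if $G[K_n]\ar{t}K_n$.
\end{lemma}

\begin{proof}
Identify the vertices of $K_n$ with $\bb Z_n$. Let $F$ be a homomorphism from $G[K_n]$ to $K_n$, and let $(P_c)_{c\in\bb Z_n}$ be the projections onto an orthonormal basis of maximally entangled vectors in $\bb C^d\otimes\bb C^d$. The elements $E_x=d\sum_cP_c\otimes F_{x,c}$ satisfy (\ref{eq_xi}) over $M_d\otimes\cl M$.

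Conversely, assume (\ref{eq_xi}). The average of the $d^2$ conjugates of $E_x$ by the Weyl unitaries of $M_d$ equals $\frac1d 1$, and hence $E_x\leq d1$. Since $(\Tr\otimes\tau)(E_x)=1$, the normalised trace of $R(E_x)$ is at least $1/n$. For $c\in\bb Z_n$, let $x+c$ be obtained by adding $c$ to every coordinate of $x$. This operation respects the identifications, and is an automorphism of $G[K_n]$. The vertices $x+c$, $c\in\bb Z_n$, are pairwise adjacent. The projections $F_{x,c}=R(E_{x+c})$ are therefore mutually orthogonal, and comparing traces shows that their sum is $1$. If $x\sim y$ then $x+c\sim y+c$, so that $F_{x,c}F_{y,c}=0$. Thus $F$ is a homomorphism over $M_d\otimes\cl M$.
\end{proof}

\begin{theorem}\label{th_xi}
Let $d\geq 2$. It is {\rm RE}-hard to decide whether $\xi_{\rm q}(G)\leq d$, and {\rm coRE}-hard to decide whether $\xi_{\rm qc}(G)\leq d$. Moreover, there exists a graph $G$ with
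$$\xi_{\rm qc}(G)=d<\xi_{\rm q}(G).$$
\end{theorem}

\begin{proof}
For $H=K_{d^2}$, we have $G_H=G[K_{d^2}]$. The hardness claims follow from Lemma \ref{l_xi} and the proof of Theorem \ref{th_main}. Choose a graph $G'$ in $\Hom_{\rm qc}(K_3)\setminus\Hom_{\rm qa}(K_3)$, and set $G=G'[K_{d^2}]$. By Theorem \ref{th_red} and Lemma \ref{l_xi}, $\xi_{\rm qc}(G)\leq d<\xi_{\rm q}(G)$. Since $G$ contains $K_{d^2}$, we also have $\xi_{\rm qc}(G)\geq d$.
\end{proof}

\subsection{Several binary relations}\label{ss_csp}

Definition \ref{d_hom} extends to a finite set $\bb A$ equipped with finitely many binary relations $R_e$. An instance is a directed graph whose arcs are labelled by the indices $e$. One requires $F_{x,\alpha}F_{y,\beta}=0$ whenever $(x,y)$ is an arc with label $e$ and $(\alpha,\beta)\notin R_e$. In this generality, the classical and the quantum boundaries of tractability differ.

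\begin{proposition}\label{p_csp}
There exists such a structure $\bb A$ whose homomorphism problem is {\rm NP}-complete for ${\rm t}={\rm loc}$, and solvable in polynomial time for every ${\rm t}\in\{{\rm q},{\rm qa},{\rm qc}\}$.
\end{proposition}

\begin{proof}
Fix a graph $X$ in $\Hom_{\rm q}(K_3)\setminus\Hom_{\rm loc}(K_3)$, and a finite dimensional homomorphism $(p_i^u)$ from $X$ to $K_3$. Let $\bb A$ consist of the pairs $(u,i)$, where $u\in X$ and $i\in I$. For each arc $(u,u')$ of $X$, let
$$R_{(u,u')}=\{((u,i),(u',j)):i\neq j\}.$$
Call an instance \emph{consistent} if there is a map $s$ from its vertices to those of $X$ such that every arc $(x,y)$ has label $(s(x),s(y))$. Consistency can be tested in polynomial time. A consistent instance has the homomorphism $F_{x,(u,i)}=\delta_{u,s(x)}p_i^u$. Conversely, in any homomorphism, an arc $(x,y)$ with label $(u,u')$ forces $\sum_iF_{x,(u,i)}=1$ and $\sum_iF_{y,(u',i)}=1$. An instance with a homomorphism over some tracial algebra is therefore consistent.

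Given a graph $G$, label the arcs of the categorical product $G\times X$ by their projections to $X$. This instance has a classical homomorphism to $\bb A$ precisely when $G\times X$ is $3$-colourable. By the theorem of El-Zahar and Sauer \cite{es}, a product of two graphs is $3$-colourable only if one of its factors is. Thus the instance has a classical homomorphism precisely when $G$ is $3$-colourable.
\end{proof}

We do not know whether the quantum homomorphism problems of every finite relational structure are either solvable in polynomial time or undecidable.


\end{document}
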